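\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb,enumitem,geometry,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\w}{\mathsf{w}}
\newcommand{\Zyg}{\dot B^1_{\infty,\infty}}
\newcommand{\dS}{\,d\mathcal{H}^d}
\newcommand{\norm}[2]{\Vert #1\Vert_{#2}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=\textnormal{(\roman*)}}
\allowdisplaybreaks

\keywords{Porous media; surface tension; free boundary problem; critical space; global solution; blow-up}
\subjclass[2020]{35R35, 35Q35, 35B44, 76S05}

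\begin{document}

\title[The one-phase Muskat problem with surface tension]{Sharp smallness conditions and finite-time blow-up for the one-phase Muskat problem with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the one-phase Muskat problem with gravity and surface tension in every dimension. We prove that an initial interface in $H^s$, $s>d/2+1$, generates a unique global solution as soon as its Zygmund seminorm $\dot B^1_{\infty,\infty}$ is below a dimensional constant. Its amplitude, slope, and Sobolev norm may be arbitrarily large. We also prove that global well-posedness fails for general graphs: there are smooth compactly supported data for which the slope blows up in finite time. These data can be taken arbitrarily small in any supercritical Besov space. In particular, smallness in $H^\sigma$ guarantees global existence if and only if $\sigma\ge d/2+1$.
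\end{abstract}

\maketitle

\section{Introduction}

A fluid that fills part of a porous medium moves according to Darcy's law. The one-phase Muskat problem asks for the evolution of the boundary between the saturated and the dry parts of the medium. Suppose that the fluid occupies
\[ \Omega_f(t)=\{(x,y)\in\R^d\times\R: y<f(x,t)\},\qquad d\ge1,\]
and let $\nu$ be the outer unit normal to $\Sigma_f(t)=\partial\Omega_f(t)$. In suitable units, the velocity $u$ and the pressure $p$ satisfy
\[ u+\nabla_{x,y}p=-\g e_{d+1},\qquad \Div_{x,y}u=0\qquad\text{in }\Omega_f(t),\]
and, in the presence of surface tension,
\[ \partial_tf=\sqrt{1+|\nabla f|^2}\,u\cdot\nu,\qquad p=H(f):=-\Div\Big(\frac{\nabla f}{\sqrt{1+|\nabla f|^2}}\Big)\qquad\text{on }\Sigma_f(t).\]
The only remaining parameter, $\g>0$, measures the strength of gravity relative to surface tension. In terms of the Dirichlet-Neumann operator $G(f)$, the system is equivalent to
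\begin{equation}\label{eq:M}
\partial_tf+G(f)\big(H(f)+\g f\big)=0,
\end{equation}
see \cite{N20}. If $f$ solves \eqref{eq:M} and $r>0$, then
\begin{equation}\label{eq:scaling}
r^{-1}f(rx,r^3t)\ \text{ solves \eqref{eq:M} with $\g$ replaced by $r^2\g$.}
\end{equation}
The spaces $\dot H^{d/2+1}$, $\dot W^{1}_{\infty}$, and $\dot B^{d/p+1}_{p,q}$ are invariant under this scaling. All of them embed into the Zygmund class $\Zyg$.

Without surface tension, the problem has a comparison principle and a global theory for large data. Dong, Gancedo, and Nguyen \cite{DGN23,DGN23b} proved global well-posedness for periodic Lipschitz graphs of any size when $d=1,2$; see also \cite{AK23,STT24}. Nguyen \cite{N22} constructed global strong solutions for small data in $\dot B^1_{\infty,1}$.

With surface tension, the equation is of third order and the comparison principle is lost. Nguyen \cite{N20} proved local well-posedness for all data in $H^s$, $s>d/2+1$. Dong and Kwon \cite{DK26} proved that the solution is global, and tends to zero in the Lipschitz norm, if the full $H^s$ norm of the data is small. They left the case of large data as an open problem \cite[Remark 2.2]{DK26}. For $d=1$ and without gravity, Agrawal and Patel \cite{AP25} constructed self-similar solutions that start from a nearly flat corner.

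Global results under a critical smallness condition are known for two fluids of equal viscosity when $d=1$, where there is an explicit contour equation. Lazar \cite{L24} treated regular data that are small in a critical norm and may have a large slope. Chen, Hu, and Nguyen \cite{CHN26a} proved global well-posedness without gravity when $(1+\norm{f_0'}{L_\infty})^K\norm{f_0}{\Zyg}$ is small, for a large exponent $K$. For general viscosities and dimensions, they proved local well-posedness in a logarithmically subcritical class \cite{CHN26b}.

In the negative direction, graphs can turn over in the two-phase problem without surface tension \cite{CCFGL12} and under surface diffusion \cite{EM01}. Mayer \cite{M93} showed that the one-sided Mullins-Sekerka flow does not preserve convexity. We are not aware of an earlier blow-up result for \eqref{eq:M}.

This paper has two main results. Theorem \ref{thm:A} gives the conclusions of \cite{DK26} on $\R^d$ when only $\norm{f_0}{\Zyg}$ is small, with a threshold that depends on nothing but $d$. Theorem \ref{thm:B} answers the large-data question in the negative. Together they identify the Sobolev and Besov norms whose smallness implies global existence (Corollary \ref{cor:sharp}).

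\subsubsection*{Idea of the proof}
Since the slope may be large, we cannot expand $G(f)$ around $|\nabla|$. We use instead that the graph of a small Zygmund function is flat in the sense of Reifenberg: in each ball it is close to a hyperplane, which depends on the ball. We show that the flow preserves this property and makes the interface $C^{1,3/4}$ below the scale $t^{1/3}$. Hershkovits \cite{H17} proved a result of this kind for mean curvature flow, by a different method. Flatness alone does not keep the interface a graph. We therefore require the relative distance to each hyperplane to be small compared with the vertical component of its normal.

The main tool is the Newtonian potential of the fluid region, evaluated in the dry region, in a frame that falls with speed $\g$. In this frame gravity does not act on the third derivatives of the potential. This is a form of Richardson's conservation of harmonic moments \cite{R72}; see \cite{EE91} for the use of the potential in Hele-Shaw flow and \cite{LTMS10} for the effect of surface tension on the moments. We show that these derivatives solve a linear third-order equation up to a quadratic error. Two further potentials, built from subharmonic kernels, are almost nondecreasing in time. They control the position and the tilt of the interface uniformly in $\g$. A compactness argument in the spirit of Simon \cite{S97} and De Silva \cite{DS11} then improves the flatness.

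The same estimates give blow-up. We take a flat graph that bends slowly until it is almost vertical. Near the steep part, the interface is governed by $\partial_tu+|\nabla|^3u=0$ over a vertical hyperplane. The graph property forces $u$ to be monotone in $y$, but this equation does not preserve monotonicity.

\subsubsection*{Organization of the paper}
Section \ref{sec:main} states the results, and Section \ref{sec:prelim} collects the known facts that we use. Section \ref{sec:flat} contains estimates for a fixed flat domain. In Section \ref{sec:prop} we prove that flatness is propagated. The main theorems are deduced in Section \ref{sec:proofs} with the help of an energy estimate, which is proved in Appendix \ref{app}.

\section{Notation and Main results}\label{sec:main}

\subsection{Notation}
We put $n=d+1$ and denote points of $\R^n$ by $X,Y,Z$. The vertical coordinate is $y$, and the vertical unit vector is $e_{d+1}$. We write $B_r(X)$ for an open ball, $B_r=B_r(0)$, and $\triangle$ for the symmetric difference of sets. For a unit vector $e$, let
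\[\Pi(X,e)=\{Y:(Y-X)\cdot e<0\}.\]
The H\"older seminorm is $[\,\cdot\,]_\alpha$, and $\norm{\psi}{(r)}=\sup|\psi|+r^{3/4}[\psi]_{3/4}$. We set $H^\infty=\bigcap_sH^s(\R^d)$. The class $\mathcal S_0$ consists of the functions $\psi$ with $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$.

We write $A\lesssim B$ for $A\le CB$. Unless stated otherwise, constants depend only on $d$. The letter $\mathcal F$ denotes a nondecreasing function. With the Littlewood-Paley projections $P_j$, we define
\[ \norm{f}{\Zyg}=\sup_{j\in\mathbb Z}2^j\norm{P_jf}{L_\infty}.\]
For $f\in L_2$ we have
\begin{equation}\label{eq:embed}
\norm{f}{\Zyg}\lesssim\norm{\nabla f}{\mathrm{BMO}}\lesssim\min\big\{\norm{\nabla f}{L_\infty},\norm{f}{\dot H^{d/2+1}}\big\}.
\end{equation}

\subsection{Main results}
We begin with global existence.

\begin{theorem}\label{thm:A}
For each $d\ge1$ there is $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. Let $\g>0$, $s>d/2+1$, and let $f_0\in H^s(\R^d)$ satisfy
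\begin{equation}\label{eq:small}
\norm{f_0}{\Zyg}<\varepsilon_0.
\end{equation}
Then \eqref{eq:M} has a unique global solution with $f|_{t=0}=f_0$ and
\[ f\in C_b([0,\infty);H^s)\cap L_2(0,\infty;\dot H^{s+3/2}),\qquad \partial_tf\in L_2(0,T;H^{s-3/2})\quad\text{for all }T>0.\]
The solution is smooth for $t>0$, and for every $\sigma>0$,
\[ \lim_{t\to\infty}\big(\norm{f(t)}{\dot H^\sigma}+\norm{f(t)}{W^1_\infty}\big)=0.\]
\end{theorem}

\begin{remark}\leavevmode
\begin{enumerate}
\item By \eqref{eq:embed}, it suffices that the Lipschitz constant of $f_0$, or its $\dot H^{d/2+1}$ norm, be small. In particular, Theorem \ref{thm:A} contains \cite[Theorems 2.1 and 2.3]{DK26} on $\R^d$. The proof does not use those theorems.
\item Let $\chi\in C_c^\infty$ with $\chi(0)=1$. The function $\varepsilon\chi(x)\sum_{j=1}^K2^{-j}\sin(2^jx_1)$ satisfies \eqref{eq:small} for a small $\varepsilon$ independent of $K$, and has slope $\varepsilon K$ at the origin. Its dilations $2^lf_0(2^{-l}x)$ also satisfy \eqref{eq:small} and have arbitrarily large amplitude.
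\end{enumerate}
\end{remark}

The next theorem shows that some restriction on the data is necessary.

\begin{theorem}\label{thm:B}
Let $d\ge1$ and $\g>0$. There is $f_0\in C_c^\infty(\R^d)$ such that, for every $r\in(0,1]$, the solution of \eqref{eq:M} with initial data $rf_0(\cdot/r)$ has maximal existence time $T_*\le r^3$, and
\[ \limsup_{t\uparrow T_*}\norm{\nabla f(t)}{L_\infty}=\infty.\]
\end{theorem}

\begin{corollary}\label{cor:sharp}
Let $\g>0$, $\sigma>0$, and $p,q\in[1,\infty]$. The following are equivalent.
\begin{enumerate}
\item There is $\varepsilon>0$ such that every $f_0\in C_c^\infty(\R^d)$ with $\norm{f_0}{B^\sigma_{p,q}}<\varepsilon$ generates a global solution of \eqref{eq:M}.
\item $\sigma\ge d/p+1$.
\end{enumerate}
\end{corollary}

Indeed, $B^\sigma_{p,q}$ embeds into $\Zyg$ when $\sigma\ge d/p+1$. Otherwise the data in Theorem \ref{thm:B} have norm $O(r^{d/p+1-\sigma})$, which tends to zero with $r$.

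Our estimates also give solutions for rough data. These include small data in the endpoint space $H^{d/2+1}$, and interfaces with small corners or with unbounded slope.

\begin{theorem}\label{thm:C}
Let $\g>0$ and let $f_0\in H^1(\R^d)$ satisfy \eqref{eq:small}. Then \eqref{eq:M} has a solution $f\in C([0,\infty);L_2)\cap C^1((0,\infty);H^\infty)$ with $f|_{t=0}=f_0$.
\end{theorem}

\begin{remark}
We do not prove uniqueness in Theorem \ref{thm:C}. In Theorem \ref{thm:B}, the unit normal stays uniformly H\"older continuous on the interface as $t\uparrow T_*$, so the breakdown is a loss of the graph parametrization. We make no claim about the later evolution of the interface as a parametrized hypersurface.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Harmonic functions}
Throughout the paper, a \emph{domain} is a set $D=\{y<F(x)\}$ with $F\in\R+H^\infty$, and $S=\partial D$. We identify functions on $S$ with functions on $\R^d$. For $g\in\R+H^\infty$, let $\phi_g$ be the unique bounded harmonic function in $D$ that equals $g$ on $S$. It is smooth up to $S$, and $\nabla\phi_g\in L_2\cap L_\infty$. Moreover, $\phi_g(Y)=\int_Sg\,d\omega^Y$. Here the harmonic measure $\omega^Y$ is a probability measure whose density is minus the normal derivative of the Green function with pole $Y$.

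We use the following classical estimates.

\begin{proposition}\label{prop:harm}\leavevmode
\begin{enumerate}
\item There is $\beta=\beta(d)\in(0,1)$ such that, if $|B_r(X)\setminus D|\ge|B_r|/4$ for all $X\in S$ and $r>0$, then
\[\omega^Y(S\setminus B_R(Y))\lesssim(\dist(Y,S)/R)^\beta\qquad\text{for }Y\in D,\ R>0.\]
\item Let $X\in S$. Suppose that, in some orthonormal coordinates, $D$ coincides in $B_{2r}(X)$ with the subgraph of a function $u$ with $\norm{\nabla u}{(r)}\le1/10$. If $U\ge0$ is harmonic in $D\cap B_r(X)$ and vanishes on $S\cap B_r(X)$, then
\[\norm{\partial_\nu U}{(r)}\lesssim\inf|\partial_\nu U|,\]
where both sides are taken over $S\cap B_{r/2}(X)$.
\item If $\norm{\nabla F}{C^{3/4}}\le M$, then $|\nabla\phi_g(x,y)|\le\mathcal F(M)\norm{g}{C^{1+1/20}}(1+F(x)-y)^{-1}$ in $D$.
\end{enumerate}
\end{proposition}

Part (i) is the boundary H\"older estimate \cite[Section 8.10]{GT}. Part (ii) combines the boundary $C^{1,\alpha}$ estimate \cite[Corollary 8.36]{GT}, the Carleson estimate \cite{K94}, and Hopf's lemma in $C^{1,\alpha}$ domains \cite{W67}. Part (iii) follows from the maximum principle, \cite[Corollary 8.36]{GT}, and the interior gradient estimate.

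The function $Q=\phi_F-y$ is harmonic in $D$, is bounded below, and vanishes on $S$. Hence $Q\ge0$. It follows that the bounded harmonic function $\partial_yQ$ is nonpositive on $S$. Thus
\begin{equation}\label{eq:Q}
0\le Q\le\norm{F}{L_\infty}+|y|,\qquad\partial_yQ\le0\qquad\text{in }D.
\end{equation}
This is the Rayleigh-Taylor sign condition; compare \cite{NP20,DK26}.

\subsection{Dirichlet-Neumann operator and local solutions}\label{subsec:local}
For $D=\Omega_f$, the Dirichlet-Neumann operator is $G(f)g=\sqrt{1+|\nabla f|^2}\,\partial_\nu\phi_g$. By \cite{ABZ14,NP20}, the map $(f,g)\mapsto G(f)g$ is continuous from $H^\infty\times H^\infty$ to $H^\infty$, and
\begin{equation}\label{eq:DN}
\norm{G(f)g}{H^{\sigma-1}}\le\mathcal F(\norm{f}{H^s})\norm{g}{H^\sigma},\qquad s>d/2+1,\quad 1/2\le\sigma\le s.
\end{equation}
Let $\mathcal Z^s(T)=C([0,T];H^s)\cap L_2(0,T;H^{s+3/2})$.

\begin{proposition}[{\cite[Theorem 1.2]{N20}}]\label{prop:LWP}
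Let $s>d/2+1$ and $f_0\in H^s$. There is $T>0$, depending only on $\norm{f_0}{H^s}$, $s$, $d$, and $\g$, such that \eqref{eq:M} has a unique solution $f\in\mathcal Z^s(T)$ with $f(0)=f_0$. Any two solutions satisfy
\[ \norm{f_1-f_2}{\mathcal Z^s(T)}\le\mathcal F\big(\norm{(f_1,f_2)}{\mathcal Z^s(T)}\big)\norm{f_1(0)-f_2(0)}{H^s}.\]
\end{proposition}

There is therefore a maximal existence time $T_*$, and $\norm{f(t)}{H^s}$ is unbounded on $[0,T_*)$ if $T_*<\infty$.

Almost every $t_1\in(0,T_*)$ satisfies $f(t_1)\in H^{s+1}$. For such $t_1$, apply the stability estimate to $f$ and its horizontal translates. It shows that $f$ is bounded in $H^{s+1}$ on compact subintervals of $[t_1,T_*)$. Hence the $H^{s+1}$ solution starting from $f(t_1)$, which equals $f$ by uniqueness, exists up to $T_*$. By induction and the equation, $f\in C^1((0,T_*);H^\infty)$. If $f_0\in H^\infty$, this holds on $[0,T_*)$, and $T_*$ does not depend on $s$.

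We call a solution in $C^1([0,T);H^\infty)$ \emph{smooth}. Multiplying \eqref{eq:M} by $g=H(f)+\g f$, we see that a smooth solution satisfies
\begin{equation}\label{eq:energy}
\mathcal E(f(t))+\int_0^t\!\int_{\Omega_f}|\nabla\phi_g|^2=\mathcal E(f(0)),\qquad
\mathcal E(f)=\int_{\R^d}\Big(\sqrt{1+|\nabla f|^2}-1+\frac\g2f^2\Big)dx.
\end{equation}

\section{Flat domains}\label{sec:flat}

\subsection{Definition and geometric properties}
We treat two weights on unit vectors at the same time:
\[ \w(e)=e\cdot e_{d+1}\quad\text{(the \emph{vertical} weight)},\qquad \w(e)=1\quad\text{(the \emph{constant} weight)}.\]
The first is used for Theorems \ref{thm:A} and \ref{thm:C}, and the second for Theorem \ref{thm:B}. Both are $1$-Lipschitz, and $|e\cdot e_{d+1}|\le\w(e)\le1$ whenever $\w(e)>0$. Let
\[\mu_\lambda(r)=\min\{1,(r/\lambda)^{3/4}\}\quad\text{for }\lambda>0,\qquad\mu_0=1.\]
Note that $\mu_\lambda(R)\le(R/r)^{3/4}\mu_\lambda(r)$ if $r\le R$ or if $r\le\lambda$.

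\begin{definition}
A domain $D$ is \emph{$(\delta,\lambda)$-flat} if, for every $X\in S$ and $r>0$, there is a unit vector $e$ with $\w(e)>0$ such that
\begin{equation}\label{eq:flat}
\big(D\,\triangle\,\Pi(X,e)\big)\cap B_r(X)\subset\{Y:|(Y-X)\cdot e|\le\kappa r\}
\end{equation}
holds with $\kappa=\delta\mu_\lambda(r)\w(e)$.
\end{definition}

We call $\kappa$ the \emph{width} in \eqref{eq:flat}. We fix any admissible choice $e(X,r)$ and write $\w(X,r)$ and $\kappa(X,r)$ for the corresponding weight and width. Flatness is invariant under translations, and a dilation only multiplies $\lambda$ by the same factor.

We set $\eta=\min\{\beta/4,1/100\}$. From now on, $\delta$ is always smaller than a suitable dimensional constant. In particular, $D$ and its complement each fill at least a quarter of every ball centered on $S$.

\begin{lemma}\label{lem:geom}
Let $D$ be $(\delta,\lambda)$-flat, $X\in S$, and $r>0$.
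\begin{enumerate}
\item If $X'\in S$, $r'>0$, and $R\ge|X-X'|+r+r'$, then
\begin{align}
\w(X',r')&\le\Big(\frac{R^2}{rr'}\Big)^{C\delta}\w(X,r)\le\Big(\frac{R^2}{rr'}\Big)^{\eta}\w(X,r),\label{eq:wchain}\\
|e(X',r')-e(X,r)|&\lesssim\delta\mu_\lambda(R)\Big(\frac{R^2}{rr'}\Big)^{\eta}\w(X,r).\label{eq:echain}
\end{align}
\item If $R\ge r$, then \eqref{eq:flat} holds in $B_R(X)$ with the vector $e(X,r)$ and the width
\[ C\delta\mu_\lambda(R)(R/r)^\eta\w(X,r)\le C(R/r)^{3/4+\eta}\kappa(X,r).\]
\item If $r\le\lambda$, then $\norm{\nu-e(X,r)}{(r)}\lesssim\kappa(X,r)$ on $S\cap B_{4r}(X)$. In $B_{2r}(X)$, the domain $D$ is the subgraph, in the direction $e(X,r)$, of a function $u$ with $\norm{\nabla u}{(r)}\lesssim\kappa(X,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider first two balls $B_r(X)\subset B_{r'}(X')$ centered on $S$, with $r'\le4r$. Suppose that \eqref{eq:flat} holds in them with $(e,\kappa)$ and $(e',\kappa')$, respectively. We claim that
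\begin{equation}\label{eq:step}
\theta:=|e-e'|\le4\kappa+32\kappa'.
\end{equation}
If $\theta>0$, let $Y=X+r(e-e')/(2\theta)$. Since $|(X-X')\cdot e'|\le\kappa'r'$, we have
\[(Y-X)\cdot e=r\theta/4,\qquad(Y-X')\cdot e'\le\kappa'r'-r\theta/4.\]
If \eqref{eq:step} failed, the first relation would give $Y\notin D$ and the second $Y\in D$.

By \eqref{eq:step}, the weights of two such balls differ by a factor of at most $1+C\delta$. In (i), we pass from $B_r(X)$ to $B_R(X)$, then to $B_{2R}(X')$, and then to $B_{r'}(X')$, in at most $C\log(R^2/rr')$ such steps. This gives \eqref{eq:wchain}. Summing \eqref{eq:step} along the chain gives \eqref{eq:echain}, provided that $C\delta\le\eta/2$. Part (ii) follows from (i) and \eqref{eq:flat} in $B_R(X)$.

For (iii), let $X'\in S\cap B_{4r}(X)$ and $\tau\le8r$. By \eqref{eq:wchain}, $\kappa(X',\tau)\lesssim(\tau/r)^{3/4-\eta}\kappa(X,r)$. Summing \eqref{eq:step} over dyadic radii gives $|e(X',\tau)-e(X,r)|\lesssim\kappa(X,r)$. Hence $\w(X',\tau)\le2\w(X,r)$, and so $\kappa(X',\tau)\le2(\tau/r)^{3/4}\kappa(X,r)$. Since $e(X',\tau)\to\nu(X')$ as $\tau\to0$, a second summation gives
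\[|\nu(X')-e(X',\tau)|\lesssim(\tau/r)^{3/4}\kappa(X,r).\]
We apply this at two points $X',X''$ with $\tau=|X'-X''|$ and use \eqref{eq:echain}. This yields the bound on $\nu$. In particular, $\nu\cdot e(X,r)\ge1/2$ on $S\cap B_{4r}(X)$. Together with (ii), this shows that each line parallel to $e(X,r)$ that meets $B_{2r}(X)$ crosses $S\cap B_{4r}(X)$ exactly once. The last assertion follows.
\end{proof}

Let $\lambda>0$. Any ball $B$ of radius $2R$ is covered by $C(1+R/\lambda)^n$ balls of radius $\min\{R,\lambda\}/10$. Hence Lemma \ref{lem:geom} (iii) gives, for $\tau\le\min\{R,\lambda\}$,
\begin{equation}\label{eq:area}
\mathcal H^d(S\cap B)+\tau^{-1}\big|\{Y\in B:\dist(Y,S)\le\tau\}\big|\lesssim R^d(1+R/\lambda).
\end{equation}

The next lemma relates flatness to norms of the graph function.

\begin{lemma}\label{lem:graph}
Let $f\in H^\infty$.
\begin{enumerate}
\item If $\norm{f}{\Zyg}\le\varepsilon$, then $\Omega_f$ is $(C\varepsilon,0)$-flat for the vertical weight.
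\item If $\Omega_f$ is $(\delta,\lambda)$-flat for either weight, then $\norm{f}{L_\infty}^{d+2}\lesssim\norm{f}{L_2}^2$. If also $\lambda>0$, then $[\nabla f]_{3/4}\le\mathcal F(\norm{\nabla f}{L_\infty})\lambda^{-3/4}$.
\item If $\Omega_f$ is $(\delta,\lambda)$-flat for the vertical weight and $\lambda>0$, then $\norm{\nabla f}{L_\infty}\lesssim(1+\norm{f}{L_\infty}/\lambda)^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Given $x_0$ and $r$, choose $j$ with $r\le2^{-j}<2r$ and put $b=\nabla P_{\le j}f(x_0)$. For $|x-x_0|\le r$, Bernstein's inequality gives
\[|f(x)-f(x_0)-b\cdot(x-x_0)|\le2\norm{P_{>j}f}{L_\infty}+r^2\norm{\nabla^2P_{\le j}f}{L_\infty}\lesssim\varepsilon r.\]
Take $e=(-b,1)/\sqrt{1+|b|^2}$. The distance to a hyperplane with normal $e$ is $e\cdot e_{d+1}$ times the vertical distance, so \eqref{eq:flat} follows.

(ii) Let $h=|f(x_0)|>0$. The region between $\Sigma_f$ and $\{y=0\}$ fills at least a quarter of $B_{h/2}((x_0,f(x_0)))$, and $|y|\ge h/2$ in this ball. The integral of $2|y|$ over that region is $\norm{f}{L_2}^2$, which proves the first bound. By Lemma \ref{lem:geom} (iii) with $r=\lambda$, and since $|\nu|=1$, we have $[\nu]_{3/4}\lesssim\lambda^{-3/4}$ on $\Sigma_f$. This implies the second bound.

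(iii) Let $X\in\Sigma_f$ and $R=\lambda+32\norm{f}{L_\infty}$. In $B_R(X)$, \eqref{eq:flat} holds with the vector $e_{d+1}$ and the width $1/16$. By \eqref{eq:step}, $\w(X,R)\ge1/2$. Lemma \ref{lem:geom} (i) and (iii) now give $\nu(X)\cdot e_{d+1}\ge\w(X,\lambda)/2\gtrsim(\lambda/R)^\eta$.
\end{proof}

\subsection{Exterior potentials}
Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\R^n$. Fix a unit vector $\bar e$; no constant will depend on it. For $Z\notin\overline D$, define
\begin{equation}\label{eq:pot}
\begin{gathered}
W(Z)=\int_D(\partial_{\bar e}^3\Gamma)(Z-Y)\,dY,\qquad\Phi(Z)=\int_D|Z-Y|^{-n-1}dY,\\
\Psi(Z)=\int_D\partial_y\big(|Z-Y|^{-d-1/8}\big)\,dY,
\end{gathered}
\end{equation}
where $\partial_y$ acts on $Y$. The function $W$ is harmonic outside $\overline D$.

Let $\rho=\rho(Z)=\dist(Z,D)$, and let $X_Z\in S$ be a point nearest to $Z$. We write $e_Z$, $\w_Z$, $\kappa_Z$ for the values of $e$, $\w$, $\kappa$ at $(X_Z,\rho)$.

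\begin{lemma}\label{lem:pot}
If $D$ is $(\delta,\lambda)$-flat and $Z\notin\overline D$, then
\[|\nabla^jW(Z)|\le C_j\kappa_Z\rho^{-1-j}\quad(j\ge0),\qquad|\rho\,\Phi(Z)-c_1|\lesssim\delta.\]
For the vertical weight we also have $|\rho^{1/8}\Psi(Z)-c_2\w_Z|\lesssim\delta\w_Z$. Here $c_1,c_2>0$ depend only on $d$.
\end{lemma}

\begin{proof}
Let $\Pi=\Pi(X_Z,e_Z)$ and $v=(Z-X_Z)/\rho$. The point $X_Z+\rho(v-e_Z)/4$ lies in $\overline{B_\rho(Z)}$, hence outside $D$. By \eqref{eq:flat}, $1-v\cdot e_Z\le4\kappa_Z$. Thus $\rho'=\dist(Z,\Pi)$ lies in $[(1-4\delta)\rho,\rho]$, and $|Z-Y|\gtrsim\rho+|Y-X_Z|$ on $D\cup\Pi$.

Suppose that $D$ is replaced by $\Pi$ in \eqref{eq:pot}. Then $\Phi(Z)=c_1/\rho'$ by scaling, and $\Psi(Z)=c_2(\rho')^{-1/8}e_Z\cdot e_{d+1}$ by the divergence theorem. Also $W$ vanishes identically outside $\overline\Pi$. Indeed, since $\Gamma$ is harmonic, each of its third derivatives is a combination of third derivatives that contain a direction parallel to $\partial\Pi$, and these integrate to zero.

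It remains to integrate over $D\triangle\Pi$. By Lemma \ref{lem:geom} (ii), for $R\ge\rho$,
\[|(D\triangle\Pi)\cap B_R(X_Z)|\lesssim R^n\min\big\{\delta\w_Z(R/\rho)^\eta,\ \kappa_Z(R/\rho)^{3/4+\eta}\big\}.\]
We sum over $R=2^i\rho$, $i\ge0$, using the first bound for $\Phi$ and $\Psi$ and the second for $\nabla^jW$. The series converge because $\eta<1/8$.
\end{proof}

We next describe limits of flat domains. Let $D_k$ be $(\delta_k,\lambda_k)$-flat with $\delta_k\to0$. For each $k$, choose an origin and orthonormal coordinates $Z=(z',z_n)$, and let $\bar e$ be the last basis vector. We say that the sequence is \emph{aligned with widths $\kappa_k$} if there are points $X_k\in S_k$ such that
\begin{equation}\label{eq:aligned}
\kappa_k=\kappa(X_k,1),\qquad|X_k|=O(1),\qquad|X_k\cdot\bar e|+|e(X_k,1)-\bar e|=O(\kappa_k).
\end{equation}

\begin{lemma}\label{lem:profile}
Suppose that \eqref{eq:aligned} holds. After passing to a subsequence, there is a continuous function $u$ on $\R^d$, with $u(z')=O(|z'|^{7/4+\eta})$ at infinity, such that for all $R,\epsilon>0$ and all large $k$,
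\begin{equation}\label{eq:profile}
\{z_n<\kappa_k(u(z')-\epsilon)\}\cap B_R\subset D_k\cap B_R\subset\{z_n<\kappa_k(u(z')+\epsilon)\}.
\end{equation}
Moreover, $W_k/\kappa_k$ converges pointwise in $\{z_n>0\}$ to a function $W_\infty$, and
\begin{equation}\label{eq:Wu}
\int_{\R^d}W_\infty(z',2)\psi(z')\,dz'=\frac12\int_{\R^d}u\,\Delta e^{-2|\nabla|}\psi\,dz'\qquad\text{for }\psi\in\mathcal S_0.
\end{equation}
\end{lemma}

We call $u$ a \emph{profile} of the sequence.

\begin{proof}
Here constants may depend on those in \eqref{eq:aligned}. By Lemma \ref{lem:geom} (ii), for all $R\ge1$,
\begin{equation}\label{eq:slab}
\big(D_k\triangle\{z_n<0\}\big)\cap B_R\subset\{|z_n|\le C\kappa_kR^{7/4+\eta}\}.
\end{equation}
In particular, for fixed $R$ and large $k$, there is a point of $S_k\cap B_R$ over each $z'$ with $|z'|\le R/2$. Let $Z,\tilde Z\in S_k\cap B_R$. We apply \eqref{eq:flat} at $(Z,2|Z-\tilde Z|)$ and use Lemma \ref{lem:geom} (i) to get
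\[\kappa_k^{-1}|z_n-\tilde z_n|\le C_R|Z-\tilde Z|^{1-\eta}\le C_R(|z'-\tilde z'|+\kappa_k)^{1-\eta}.\]
By the Arzel\`a-Ascoli argument, a subsequence of the sets $\{(z',z_n/\kappa_k):Z\in S_k\}$ converges locally uniformly to the graph of a continuous function $u$. Now \eqref{eq:slab} gives the growth bound. It also shows that $D_k$ lies on the lower side, which proves \eqref{eq:profile}.

The potential $W$ of a half-space vanishes, so
\[W_k(Z)=\int(\mathbf 1_{D_k}-\mathbf 1_{\{z_n<0\}})(Y)\,\partial_n^3\Gamma(Z-Y)\,dY.\]
By \eqref{eq:slab}, the region $|Y|>R\ge2|Z|+1$ contributes $O(\kappa_kR^{-1/4+\eta})$. Hence \eqref{eq:profile} implies
\[ \kappa_k^{-1}W_k(Z)\to\int_{\R^d}\partial_n^3\Gamma(z'-\zeta,z_n)u(\zeta)\,d\zeta.\]
Finally, $\partial_n^3\Gamma(\cdot,z_n)$ is the kernel of $\frac12\Delta e^{-z_n|\nabla|}$, so \eqref{eq:Wu} follows from Fubini's theorem.
\end{proof}

\subsection{Estimates on the curvature terms}
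Let $H$ be the mean curvature of $S$. Flatness gives no pointwise bound on $H$, but it controls the integrals that we need.

\begin{lemma}\label{lem:curv}
Let $D$ be $(\delta,\lambda)$-flat with $\lambda>0$, let $Z\notin\overline D$, and put $J=\rho^{-3}+\rho^{-1/2}\lambda^{-5/2}$. Then
\begin{equation}\label{eq:tilt}
\int_S|Z-Y|^{-n-3}|\nu-e_Z|^2\dS\lesssim\kappa_Z^2\rho^{-1}J.
\end{equation}
If $h(Y)$ is the integrand of $\Phi(Z)$ and $a=1$, or the integrand of $\Psi(Z)$ and $a=1/8$, then
\begin{equation}\label{eq:flux}
\Big|\int_Sh\,\partial_\nu\phi_H\dS\Big|\lesssim\delta\w_Z\rho^{-a}J.
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ range over the numbers $2^i\rho$, $i\ge0$, and set
\[A_R=\{R\le|Y-Z|<2R\},\qquad r_R=\min\{R,\lambda\},\qquad\Theta_R=(R/\rho)^\eta(1+R/\lambda)^\eta.\]
By \eqref{eq:wchain}, $\w(X,r_R)\lesssim\Theta_R\w_Z$ for $X\in S$ with $|X-Z|\lesssim R$. We sum the series below by means of
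\[1+R/\lambda\le(R/\rho)(1+\rho/\lambda),\qquad\rho^{-3}(1+\rho/\lambda)^{5/2}\lesssim J.\]

\emph{Step 1.} By Lemma \ref{lem:geom} (i) and (iii), $|\nu-e_Z|\lesssim\kappa_Z(R/\rho)^{3/4}\Theta_R$ on $S\cap A_R$. By \eqref{eq:area}, the left side of \eqref{eq:tilt} is at most
\[C\kappa_Z^2\sum_RR^{-4}(R/\rho)^{3/2}\Theta_R^2(1+R/\lambda)\lesssim\kappa_Z^2\rho^{-1}J.\]

\emph{Step 2.} If $X\in S$, $r\le\lambda$, and $\psi$ is supported in $S\cap B_{r/2}(X)$, then
\begin{equation}\label{eq:patch}
\Big|\int_SH\psi\dS\Big|\lesssim\kappa(X,r)r^{d-1}\norm{\psi}{(r)}.
\end{equation}
To see this, rescale to $r=1$ and use the graph function $u$ of Lemma \ref{lem:geom} (iii). Let $\chi$ be a cutoff supported in $\{|z'|<1\}$ and equal to $1$ near $\{|z'|\le1/2\}$. The integral equals
\[-\int_{\R^d}\Div\Big(\frac{\chi\nabla u}{\sqrt{1+|\nabla u|^2}}\Big)\,\psi\sqrt{1+|\nabla u|^2}\,dz'.\]
For functions supported in the unit ball, the $C^{3/4}$ norm controls the $H^{1/2}$ norm. Since $\Div$ maps $H^{1/2}$ to $H^{-1/2}$, \eqref{eq:patch} follows.

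For each $r\le\lambda$, fix a maximal $r/8$-separated set $\{X_i\}\subset S$. Fix also a partition of unity $\{\zeta_i\}$ on $S$ with $\zeta_i$ supported in $B_{r/2}(X_i)$ and $\norm{\zeta_i}{(r)}\lesssim1$. These balls have bounded overlap.

\emph{Step 3.} We have $|\nabla^jh|\lesssim|Z-Y|^{-n-a-j}$ for $j\le2$. Green's formula gives
\begin{equation}\label{eq:green}
\int_Sh\,\partial_\nu\phi_H\dS=\int_SH\,\partial_\nu h\dS-\int_D\phi_H\Delta h\,dY.
\end{equation}
Split the first integral on the right by a smooth dyadic partition in $|Y-Z|$. Split the part at distance about $R$ further by the partition at scale $r_R$. This produces at most $C(R/r_R)^n$ pieces, each with $\norm{\cdot}{(r_R)}\lesssim R^{-n-a-1}$. By \eqref{eq:patch},
\[\Big|\int_SH\,\partial_\nu h\dS\Big|\lesssim\delta\w_Z\sum_RR^{-3-a}\Theta_R(1+R/\lambda)^2\lesssim\delta\w_Z\rho^{-a}J.\]

\emph{Step 4.} Let $Y\in D\cap A_R$. Put $\sigma=\dist(Y,S)\le2R$ and $r=\min\{\sigma/2,\lambda\}$. We split $\phi_H(Y)=\int_SH\,d\omega^Y$ by the partition at scale $r$. Proposition \ref{prop:harm} (ii), applied to the Green function with pole $Y$, and \eqref{eq:patch} give
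\[|\phi_H(Y)|\lesssim r^{-1}\sum_i\kappa(X_i,r)\,\omega^Y(B_{r/2}(X_i)).\]
For $j\ge0$, consider the indices with $2^jR\le R+|X_i-Y|<2^{j+1}R$. Their balls have total harmonic measure $O(2^{-j\beta})$ by Proposition \ref{prop:harm} (i). Their weights are at most $C\w_Z(4^jR^2/\rho r)^\eta$ by \eqref{eq:wchain}. Since $2\eta<\beta$,
\[|\phi_H(Y)|\lesssim\delta\w_Z\frac{\mu_\lambda(r)}r\Big(\frac{R^2}{\rho r}\Big)^\eta.\]
Where $\sigma\ge r_R$, this is $O(\delta\w_Z\Theta_R/r_R)$. Where $\sigma$ is comparable to $2^{-j}r_R$, $j\ge0$, it is $O(\delta\w_Z\Theta_R2^{-j(3/4-\eta)}/\sigma)$. Hence \eqref{eq:area} gives
\[\int_{D\cap A_R}|\phi_H|\,dY\lesssim\delta\w_Z\Theta_RR^d(1+R/\lambda).\]
The last integral in \eqref{eq:green} is therefore bounded by
\[C\delta\w_Z\sum_RR^{-3-a}\Theta_R(1+R/\lambda)\lesssim\delta\w_Z\rho^{-a}J.\qedhere\]
\end{proof}

\section{Propagation of flatness}\label{sec:prop}

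For a smooth solution $f$ of \eqref{eq:M}, we pass to the falling frame by setting
\[F=f+\g t,\qquad D_t=\{y<F(x,t)\},\qquad S_t=\partial D_t.\]
Thus $D_t$ is a translate of $\Omega_f(t)$. The scaling \eqref{eq:scaling} replaces $D_t$ by $r^{-1}D_{r^3t}$. The quantities of Section \ref{sec:flat} now depend on $t$. The goal of this section is the following a priori estimate, which holds for either weight.

\begin{theorem}\label{thm:flat}
There are $\delta_0>0$ and $C_0\ge8$, depending only on $d$, with the following property. Let $\g>0$ and $0<\delta\le\delta_0$, and let $f$ be a smooth solution on $[0,T)$. If $D_0$ is $(\delta/C_0,0)$-flat, then $D_t$ is $(\delta,t^{1/3})$-flat for all $t\in[0,T)$.
\end{theorem}

We say that a smooth solution is \emph{$\delta$-flat on $[0,t_0]$} if $D_t$ is $(\delta,t^{1/3})$-flat for all $t\in[0,t_0]$.

\subsection{Evolution of the potentials}

\begin{lemma}\label{lem:evol}
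Let $f$ be $\delta$-flat on $[0,t_0]$, $0<t\le t_0$, and $Z\notin\overline{D_t}$. Put $J=\rho^{-3}+\rho^{-1/2}t^{-5/6}$. Then, at $(Z,t)$,
\begin{gather}
|\partial_tW-\partial_{e_Z}^3W|\lesssim\delta\kappa_Z\rho^{-1}J,\label{eq:Wt}\\
\Big|\partial_t\Phi-3(n+1)\g\int_{D_t}Q\,|Z-Y|^{-n-3}dY\Big|\lesssim\delta\rho^{-1}J.\label{eq:Phit}
\end{gather}
In particular, $\partial_t\log\Phi\ge-C\delta J$. For the vertical weight, also $\partial_t\log\Psi\ge-C\delta J$.
\end{lemma}

Here $\partial_{e_Z}^3W$ stands for $\nabla^3W(e_Z,e_Z,e_Z)$.

\begin{proof}
By \eqref{eq:M}, the normal velocity of $S_t$ is $-\partial_\nu\phi_H-\g\partial_\nu Q$. Let $h$ be one of the three integrands in \eqref{eq:pot}. Since $Q=0$ on $S_t$, Green's formula gives
\begin{equation}\label{eq:moment}
\frac d{dt}\int_{D_t}h\,dY=\g\int_{D_t}Q\,\Delta h\,dY-\int_{S_t}h\,\partial_\nu\phi_H\dS.
\end{equation}
There are no contributions from infinity, because $\nabla Q$ is bounded and $\nabla^jh=O(|Y|^{-n-1/8-j})$.

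For $\Phi$, this identity and \eqref{eq:flux} give \eqref{eq:Phit}. For $\Psi$ we have $h=\partial_y\varphi$, where $\varphi=|Z-Y|^{-d-1/8}$ is subharmonic in $D_t$. By \eqref{eq:Q},
\[\int_{D_t}Q\,\Delta h\,dY=-\int_{D_t}\partial_yQ\,\Delta\varphi\,dY\ge0.\]
Both logarithmic bounds now follow from \eqref{eq:Q}, \eqref{eq:flux}, and Lemma \ref{lem:pot}.

For $W$, the integrand $h$ is harmonic, so the gravity term in \eqref{eq:moment} vanishes. Write $A=\nabla^2h$. By Green's formula and the divergence theorem on $S_t$,
\[\partial_tW=-\int_{S_t}H\,\partial_\nu h\dS=-\int_{S_t}\Div_{S_t}\nabla h\dS=\int_{S_t}A(\nu,\nu)\dS.\]
With $e=e_Z$, the identity $1=\nu\cdot e+|\nu-e|^2/2$ gives
\[A(\nu,\nu)=2A(e,\nu)-A(e,e)\,e\cdot\nu+O(|A||\nu-e|^2).\]
The first term integrates to $2\int_{D_t}\Delta\partial_eh=0$. The second integrates to $-\int_{D_t}\partial_e^3h=\partial_e^3W(Z)$. The last is estimated by \eqref{eq:tilt} and $\kappa_Z\le\delta$.
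\end{proof}

Since $\g$ is arbitrary, the interface $S_t$ may advance at any speed. The next lemma shows that it cannot retreat quickly, and that the weight cannot drop quickly.

\begin{lemma}\label{lem:back}
There is $c_0=c_0(d)>0$ with the following property. Let $f$ be $\delta$-flat on $[0,t_0]$, $Z\notin\overline{D_{t_0}}$, and $\rho_0=\rho(Z,t_0)$. If $0\le t\le t_0$ and $\delta(1+(t_0-t)\rho_0^{-3})\le c_0$, then
\[\rho(Z,t)\ge\frac{\rho_0}2,\qquad\w_Z(t)\le2\Big(\frac{\rho(Z,t)}{\rho_0}\Big)^{1/8}\w_Z(t_0).\]
\end{lemma}

\begin{proof}
Let $\tau=(t_0-t)\rho_0^{-3}$. As long as $\rho(Z,\cdot)\ge\rho_0/2$ on $[t,t_0]$, we have
\[\delta\int_t^{t_0}J\lesssim\delta(\tau+\tau^{1/6})\lesssim c_0,\]
and so $\Phi(Z,t)\le e^{Cc_0}\Phi(Z,t_0)$. For small $c_0$, Lemma \ref{lem:pot} then gives $\rho(Z,t)\ge3\rho_0/4$. The first bound follows by continuity in $t$. For the constant weight, it implies the second. For the vertical weight, the second bound follows from $\Psi(Z,t)\le e^{Cc_0}\Psi(Z,t_0)$ and Lemma \ref{lem:pot}.
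\end{proof}

\subsection{Linearization}

\begin{proposition}\label{prop:lin}
Let $f_k$ be smooth solutions, with arbitrary parameters $\g_k>0$, that are $\delta_k$-flat on $[0,t_k]$. Assume that $\delta_k\to0$ and $0<t_k\to t_*\in[0,\infty]$. Suppose that the domains $D^k_{t_k}$ are aligned with widths $\kappa_k$ and have profile $u$.
\begin{enumerate}
\item If $D_0^k$ is $(\varepsilon_k,0)$-flat with $\varepsilon_k/\delta_k\to0$, then $u$ is affine.
\item Suppose that $t_*<\infty$ and that the domains $D^k_0$ are aligned in the same coordinates, with the same widths and with profile $u_0$. Then
\[\int_{\R^d}u\,\psi=\int_{\R^d}u_0\,e^{-t_*|\nabla|^3}\psi\qquad\text{for all }\psi\in\mathcal S_0.\]
\end{enumerate}
\end{proposition}

\begin{proof}
In case (i), we use at $t=0$ the vectors $e(X,r)$ given by the $(\varepsilon_k,0)$-flatness.

\emph{Step 1. Bounds.} Fix a compact set $K\subset\{z_n>0\}$ and $\tau>0$. Let $I_k=[(t_k-\tau)_+,t_k]$, and take $k$ large. Uniformly for $Z\in K$, we have $\rho(Z,t_k)\to z_n$ by \eqref{eq:profile} and $\w_Z(t_k)/\w(X_k,1)\to1$ by \eqref{eq:wchain}. For $(Z,t)\in K\times I_k$ and $\rho=\rho(Z,t)$, Lemma \ref{lem:back} gives
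\begin{equation}\label{eq:dry}
\rho\ge z_n/3,\qquad\w_Z(t)\le3(\rho/z_n)^{1/8}\w(X_k,1).
\end{equation}
Let $C_*$ denote constants that depend only on $d$ and $t_*$. Then
\[\mu_{t^{1/3}}(\rho)\le C_*(1+\rho)^{3/4}\mu_{t_k^{1/3}}(1).\]
Indeed, if $t_*<\infty$, the last factor is bounded below. If $t_*=\infty$, then $t\ge t_k/2\ge1$. Consequently,
\begin{equation}\label{eq:kappa}
\frac{\kappa_Z(t)}{\kappa_k\,\rho}\le C_*\frac{(1+\rho)^{3/4}}{\rho^{7/8}z_n^{1/8}}\le C_*\frac{(1+z_n)^{3/4}}{z_n}.
\end{equation}
By Lemma \ref{lem:pot}, $|\nabla^jW_k|\le C_{j,K}\kappa_k\rho^{-j}$ on $K\times I_k$. Also $|W_k|\le C_*\kappa_k$ on the part where $z_n\ge1$.

\emph{Step 2. The limit equation.} By \eqref{eq:Wt} and Step 1,
\begin{equation}\label{eq:approx}
\kappa_k^{-1}|\partial_tW_k-\partial_n^3W_k|\le C_K\big(\delta_k(1+t^{-5/6})+\rho^{-3}|e_Z-\bar e|\big)\qquad\text{on }K\times I_k.
\end{equation}
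We claim that the last term tends to zero uniformly. Otherwise there are points $(Z_k,t_k')\in K\times I_k$ such that, along a subsequence, $\rho$ is bounded, $X_{Z_k}\to X$, and $e_{Z_k}\to e\ne\bar e$. By Lemma \ref{lem:geom} (ii), each point of $\Pi(X,e)$ belongs to $D^k_{t_k'}$ for large $k$. On the other hand, \eqref{eq:dry} holds for every compact set, so each point of $\{z_n>0\}$ lies outside $D^k_{t_k'}$ for large $k$. The two half-spaces are therefore disjoint. This forces $e=\bar e$, a contradiction.

Define $w_k(Z,\theta)=\kappa_k^{-1}W_k(Z,(t_k-\theta)_+)$ for $\theta\ge0$. By Step 1 and \eqref{eq:approx}, these functions are bounded and equicontinuous on compact subsets of $\{z_n>0\}\times[0,\infty)$. A subsequence converges locally uniformly to a function $w$. This function is harmonic in $Z$, satisfies $|w|\le C_*$ for $z_n\ge1$, and solves
\[\partial_\theta w=-\partial_n^3w\quad\text{for }0<\theta<t_*,\qquad w(\cdot,0)=W_\infty.\]
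If $t_*<\infty$, then also $w(\cdot,t_*)=\lim\kappa_k^{-1}W_k(\cdot,0)$.

\emph{Step 3. Duality.} A bounded harmonic function on $\{z_n\ge1\}$ is the Poisson integral of its boundary values. Hence, for $\psi\in\mathcal S_0$,
\[\int\partial_n^3w(z',2,\theta)\,\psi\,dz'=-\int w(z',2,\theta)\,|\nabla|^3\psi\,dz'.\]
It follows that $\int w(z',2,\theta)e^{-\theta|\nabla|^3}\psi\,dz'$ is constant in $\theta$ on $(0,t_*)$. By \eqref{eq:Wu}, for every finite $\theta\in[0,t_*]$,
\begin{equation}\label{eq:dual}
\frac12\int u\,\Delta e^{-2|\nabla|}\psi\,dz'=\int w(z',2,\theta)\,e^{-\theta|\nabla|^3}\psi\,dz'.
\end{equation}
The operator $\Delta e^{-2|\nabla|}$ is a bijection of $\mathcal S_0$. Thus (ii) follows from \eqref{eq:dual} with $\theta=t_*$ and from \eqref{eq:Wu} for $u_0$.

In case (i), we show that the left side of \eqref{eq:dual} vanishes. If $t_*=\infty$, this follows from $\norm{e^{-\theta|\nabla|^3}\psi}{L_1}\to0$ as $\theta\to\infty$. If $t_*<\infty$, apply Lemma \ref{lem:pot} at $t=0$ with $\varepsilon_k$ in place of $\delta$. Together with \eqref{eq:kappa}, it gives $|W_k(\cdot,0)|\le C_K(\varepsilon_k/\delta_k)\kappa_k$ on $K$, so $w(\cdot,t_*)=0$. In both cases $\hat u$ is supported at the origin, and $u$ is a polynomial. Since its growth is subquadratic, $u$ is affine.
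\end{proof}

\subsection{Proof of Theorem \ref{thm:flat}}

\emph{Step 1. Improvement.} We claim that $\delta_0$ and $C_0$ can be chosen so that the following holds for all $\delta\le\delta_0$ and $\g>0$. If $D_0$ is $(\delta/C_0,0)$-flat and $f$ is $\delta$-flat on $[0,t_0]$, then $D_{t_0}$ is $(\delta/8,t_0^{1/3})$-flat.

Suppose not. For each large $k$ there is then a counterexample with $\delta_k\le1/k$, $C_0=k$, and a time $t_k>0$. The improved flatness fails in some ball $B_{r_k}(X_k)$. By \eqref{eq:scaling} we may assume that $r_k=1$.

Choose coordinates with origin $X_k$ and $\bar e=e(X_k,1)$. The domains $D^k_{t_k}$ are then aligned. By Lemma \ref{lem:profile} and Proposition \ref{prop:lin} (i), a subsequence has an affine profile. Since $0\in S^k_{t_k}$, this profile has the form $u=b\cdot z'$. Let $e_k'$ be the unit vector in the direction $(-\kappa_kb,1)$. By \eqref{eq:profile}, \eqref{eq:flat} holds in $B_1(X_k)$ with the vector $e_k'$ and width $o(\kappa_k)$. Also,
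\[\w(e_k')\ge\w(\bar e)-|b|\kappa_k\ge\w(\bar e)/2,\qquad\text{so}\qquad\frac{\delta_k}8\mu_{t_k^{1/3}}(1)\w(e'_k)\ge\frac{\kappa_k}{16}.\]
Thus the improved flatness holds in $B_1(X_k)$ for large $k$, a contradiction.

\emph{Step 2. Continuity.} Fix $T'\in(0,T)$ and write $\bar\mu=\mu_{(T')^{1/3}}$. We find $\tau>0$ with the following property. If $D_t$ is $(\delta/8,t^{1/3})$-flat and $t\le t'\le\min\{t+\tau,T'\}$, then $D_{t'}$ is $(\delta,(t')^{1/3})$-flat.

Let $M$ bound $|\nabla^2f|$ on $[0,T']$. By Taylor's formula, \eqref{eq:flat} holds with $e=\nu(X)$ and width $Mr\w(e)$. Choose $r_0>0$ so that $Mr\le\delta\bar\mu(r)$ for $r\le r_0$. It remains to treat $r\ge r_0$. Choose $\tau$ so that, for all such $r$ and all $t,t'$ as above,
\[\mu_{t^{1/3}}(r)\le\frac32\mu_{(t')^{1/3}}(r),\qquad\epsilon:=\norm{F(t')-F(t)}{L_\infty}\le\frac\delta8\bar\mu(r_0)r_0.\]
Given $X'\in S_{t'}$, let $X\in S_t$ lie on the same vertical line. Let $e=e(X,2r)$ be given by the $(\delta/8,t^{1/3})$-flatness, and put
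\[\ell=\Big(\frac\delta4\mu_{t^{1/3}}(2r)\,r+2\epsilon\Big)\w(e)\le\delta\mu_{(t')^{1/3}}(r)\,\w(e)\,r.\]
Let $Y\in B_r(X')$, so that $Y\pm\epsilon e_{d+1}\in B_{2r}(X)$. Recall that $|e\cdot e_{d+1}|\le\w(e)$. If $(Y-X')\cdot e>\ell$, then $Y-\epsilon e_{d+1}\notin D_t$, and so $Y\notin D_{t'}$. If $(Y-X')\cdot e<-\ell$, then $Y+\epsilon e_{d+1}\in D_t$, and so $Y\in D_{t'}$. This is the required flatness.

Starting from $t=0$ and alternating Steps 2 and 1, we reach $T'$ in finitely many steps. Since $T'<T$ is arbitrary, the theorem follows. \qed

\section{Global well-posedness and blow-up}\label{sec:proofs}

\subsection{Energy estimates}
Nguyen \cite{N20} suggested that a H\"older bound on $\nabla f$ should suffice to continue a solution. We need the following quantitative version for the exponent $3/4$. Its proof is in Appendix \ref{app}.

\begin{proposition}\label{prop:cont}
Let $f$ be a smooth solution on $[t_1,T)$ with $\mathcal E(f(t_1))\le M$ and $\norm{\nabla f(t)}{C^{3/4}}\le M$ for all $t$. Let $m\ge m_0(d)$ be an integer. Then
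\begin{equation}\label{eq:low}
\sup_{t_1\le t<T}\norm{f(t)}{H^1}^2+\int_{t_1}^T\norm{f}{\dot H^{1/2}}^2dt\le C.
\end{equation}
Moreover, there is a function $E(t)$, comparable to $\norm{f}{\dot H^m}^2+\norm{f}{\dot H^{m+1}}^2$, such that
\begin{equation}\label{eq:high}
E'+c\norm{f}{\dot H^{m+5/2}}^2\le C\norm{f}{\dot H^{1/2}}^2.
\end{equation}
All constants depend only on $d$, $m$, $M$, and $\g$. In particular, $f$ is bounded in $H^{m+1}$ on $[t_1,T)$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:A}}
We use the vertical weight. By Lemma \ref{lem:graph} (i), we can fix $\varepsilon_0(d)$ so that $\Omega_{f_0}$ is $(\delta_0/C_0,0)$-flat for every $f_0\in H^\infty$ that satisfies \eqref{eq:small}. For such data, Theorem \ref{thm:flat} shows that $\Omega_f(t)$ is $(\delta_0,t^{1/3})$-flat for all $t<T_*$. By \eqref{eq:energy} and Lemma \ref{lem:graph} (ii) and (iii), for every $t_1\in(0,T_*)$,
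\begin{equation}\label{eq:apriori}
\sup_{0\le t<T_*}\norm{f(t)}{L_\infty}\le C(d,\g,\mathcal E_0),\qquad\sup_{t_1\le t<T_*}\norm{\nabla f(t)}{C^{3/4}}\le C(d,\g,\mathcal E_0,t_1),
\end{equation}
where $\mathcal E_0$ is any upper bound for $\mathcal E(f_0)$. By Proposition \ref{prop:cont}, every Sobolev norm of $f$ is bounded on $[t_1,T_*)$. Hence $T_*=\infty$.

By \eqref{eq:low} and \eqref{eq:high}, $f\in L_2(t_1,\infty;\dot H^\sigma)$ for every $\sigma\ge1/2$. Thus $E$ is integrable, and $E'$ is bounded above by an integrable function. It follows that $E(t)\to0$. Interpolation with the $L_2$ bound gives convergence to zero in $\dot H^\sigma$ for all $\sigma>0$, and in $W^1_\infty$.

Now let $f_0\in H^s$ satisfy \eqref{eq:small}. The local solution is continuous in $H^s$, so $f(t_0)$ satisfies \eqref{eq:small} for small $t_0>0$. Also $f(t_0)\in H^\infty$ by Section \ref{subsec:local}. We apply the preceding argument from time $t_0$. Uniqueness follows from Proposition \ref{prop:LWP}, and the assertion on $\partial_tf$ follows from \eqref{eq:DN} with $\sigma=s-1/2$. \qed

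\subsection{Proof of Theorem \ref{thm:C}}
Let $f_{0,k}$ be mollifications of $f_0$ by a nonnegative kernel. They satisfy \eqref{eq:small}, and $\mathcal E(f_{0,k})\le\mathcal E(f_0)$ by convexity. The corresponding global solutions $f_k$ satisfy \eqref{eq:apriori} uniformly in $k$.

Fix $t_1>0$. By \eqref{eq:low}, \eqref{eq:high}, and interpolation,
\[E'+cE^{(m+5/2)/(m+1)}\le C\qquad\text{for }t\ge t_1.\]
Since the exponent exceeds $1$, this bounds $E$ on $[2t_1,\infty)$ independently of $E(t_1)$. By \eqref{eq:DN}, $f_k$ and $\partial_tf_k$ are therefore bounded in every $H^m$ on $[2t_1,\infty)$, uniformly in $k$.

A subsequence converges locally uniformly for $t>0$, with all spatial derivatives, to a function $f$ that is locally Lipschitz in time with values in every $H^m$. The harmonic extensions of $g_k=H(f_k)+\g f_k$ satisfy uniform Schauder estimates. By uniqueness of bounded harmonic extensions, they converge locally in $C^1$, up to the boundary, to the extension of $H(f)+\g f$. Hence $f$ solves \eqref{eq:M} for $t>0$, belongs to $C^1((0,\infty);H^\infty)$, and satisfies $\mathcal E(f(t))\le\mathcal E(f_0)$.

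It remains to identify the initial value. Choose $\zeta\in C_c^\infty(\R)$ equal to $1$ on the ranges of all $f_k$. For $\psi\in C_c^\infty(\R^d)$,
\[\Big|\int\psi\,\partial_tf_k\,dx\Big|=\Big|\int_{\Omega_{f_k}}\nabla\phi_{g_k}\cdot\nabla\big(\psi(x)\zeta(y)\big)\Big|\le C_\zeta\norm{\nabla\phi_{g_k}}{L_2}\norm{\psi}{H^1}.\]
By \eqref{eq:energy}, $\norm{f(t)-f_0}{H^{-1}}=O(t^{1/2})$. Thus $f(t)\rightharpoonup f_0$ in $L_2$ as $t\to0$. The area term in $\mathcal E$ is lower semicontinuous under this convergence, and $\mathcal E(f(t))\le\mathcal E(f_0)$. Hence $\limsup_{t\to0}\norm{f(t)}{L_2}\le\norm{f_0}{L_2}$, and the convergence is strong. \qed

\subsection{Proof of Theorem \ref{thm:B}}
We use the constant weight and the coordinates
\[z'=(x_2,\dots,x_d,y),\qquad z_n=x_1.\]
When $d=1$, this means $z'=y$.

\emph{Step 1. The initial data.} Fix a smooth nondecreasing function $\vartheta$ with $\vartheta=0$ on $[0,1]$ and $\vartheta=1$ on $[2,\infty)$. For large $k$, choose a smooth nonincreasing function $\theta_k:[0,\infty)\to[0,\pi/2)$ with compact support such that
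\[\theta_k(r)=\frac\pi2-\frac1{k^2}-\frac{\vartheta(r)}k\quad\text{for }r\le k,\qquad|r\theta_k'(r)|\lesssim\frac1k\quad\text{for all }r.\]
This is possible because $\int^\infty dr/r$ diverges. Put
\[v_k(r)=\sin\theta_k(r)\,e_1+\cos\theta_k(r)\,e_{d+1},\qquad\Xi_k(X)=X\cdot v_k(|X|),\qquad D_0^k=\{\Xi_k<0\}.\]
The function $\Xi_k$ is smooth, and linear near the origin. At a zero of $\Xi_k$ we have $(x_1,y)=\tau(-\cos\theta_k,\sin\theta_k)$ for some $\tau\in\R$. Therefore, at such a point,
\[\partial_y\Xi_k=\cos\theta_k-\frac{\tau^2}{|X|}\,\theta_k'\sin\theta_k>0,\]
where the last term is absent near the origin. Moreover, $\Xi_k=y$ for large $|X|$. Hence $D_0^k=\Omega_{\varphi_k}$ for some $\varphi_k\in C_c^\infty(\R^d)$.

We check that $D_0^k$ is $(C/k,0)$-flat. Let $\Xi_k(X)=0$, $r>0$, and $e=v_k(\max\{|X|,r\})$. It suffices to show that
\[|\Xi_k(Y)-(Y-X)\cdot e|\lesssim r/k\qquad\text{on }B_r(X).\]
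If $|X|\ge2r$, this holds because $\nabla\Xi_k=e+O(1/k)$ on the ball. If $|X|<2r$, it holds because
\[|\Xi_k(Y)-Y\cdot e|\lesssim k^{-1}|Y|\big(1+|\log(|Y|/r)|\big)\lesssim r/k\qquad\text{for }|Y|\le3r.\]

By Theorem \ref{thm:flat}, there is $C_1=C_1(d)$ such that, for large $k$ and every value of the gravity parameter, the solution with data $\varphi_k$ is $\delta_k$-flat as long as it exists, where $\delta_k=C_1/k$.

In $B_k$, the initial interface is given by $x_1=-y\tan(k^{-2}+\vartheta(|X|)/k)$. Thus the domains $D_0^k$ are aligned, with $X_k=0$ and widths $\delta_k$. Their profile is
\[u_0(z')=-y\,\vartheta(|z'|)/C_1.\]

\emph{Step 2. The linear flow.} Since $u_0+y/C_1\in C_c^\infty(\R^d)$, we may define
\[U(\cdot,t)=-y/C_1+e^{-t|\nabla|^3}(u_0+y/C_1).\]
The function $q=-\partial_yu_0$ is nonnegative, vanishes for $|z'|\le1$, and equals $1/C_1$ for $|z'|\ge2$. For $|z'|<1$, the singular integral formula for $|\nabla|$ reads
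\[|\nabla|q(z')=-c_d\int_{\R^d}\frac{q(\zeta)}{|z'-\zeta|^{d+1}}\,d\zeta,\qquad c_d>0.\]
Applying $-\Delta$, we find
\[\partial_t\partial_yU(0,0)=|\nabla|^3q(0)=3(d+1)c_d\int_{\R^d}\frac{q(\zeta)}{|\zeta|^{d+3}}\,d\zeta>0.\]
As $\partial_yU(0,0)=0$, we can fix $t_*\in(0,1]$ with
\begin{equation}\label{eq:turn}
\partial_yU(0,t_*)>0.
\end{equation}

\emph{Step 3. Position of the interface.} We claim that there are $k$ and $\g_0>0$ such that the solution with data $\varphi_k$ has $T_*\le t_*$ whenever the gravity parameter lies in $(0,\g_0]$. Suppose not. For each large $k$ there are then arbitrarily small values $\g_k\le1$ for which the solution $f_k$ exists beyond $t_*$. By \eqref{eq:energy} and Lemma \ref{lem:graph} (ii), $\norm{f_k(t)}{L_\infty}\le C(k)\g_k^{-1/(d+2)}$. We can therefore choose $\g_k$ so that
\[\g_k\Big(1+\sup_{t\le t_*}\norm{F_k(t)}{L_\infty}\Big)\le k^{-2}.\]

Fix $Z$ with $1\le z_n\le2$. Then $\rho(Z,0)=z_n+O(\delta_k)$. As long as $1/2\le\rho(Z,t)\le3$, \eqref{eq:Q} shows that the gravity term in \eqref{eq:Phit} is $O((1+|Z|)k^{-2})$. Hence $|\partial_t\Phi|\lesssim\delta_kt^{-5/6}$ for large $k$. By Lemma \ref{lem:pot} and continuity in $t$,
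\begin{equation}\label{eq:pos}
|\rho(Z,t_*)-\rho(Z,0)|\le C\delta_k\qquad\text{for }k\ge k(Z),
\end{equation}
with $C$ independent of $Z$.

Let $X_k\in S^k_{t_*}$ be nearest to the point $(z',z_n)=(0,1)$, and let $\tilde e_k=e(X_k,1)$. By \eqref{eq:pos}, the points $X_k$ are bounded. For each fixed $Z$ as above, Lemma \ref{lem:geom} (ii) and \eqref{eq:pos} give
\[(Z-X_k)\cdot\tilde e_k=\rho(Z,t_*)+O(\delta_k)=z_n+O(\delta_k).\]
Using this at $n+1$ affinely independent points, we get $\tilde e_k=\bar e+O(\delta_k)$ and $X_k\cdot\bar e=O(\delta_k)$. Since $t_*\le1$, we also have $\kappa(X_k,1)=\delta_k$. Thus the domains $D^k_{t_*}$ are aligned with widths $\delta_k$. Let $u$ be the profile of a subsequence.

\emph{Step 4. The contradiction.} By \eqref{eq:profile} and the continuity of the profiles,
\[\rho(Z,t_*)=z_n-\delta_ku(z')+o(\delta_k),\qquad\rho(Z,0)=z_n-\delta_ku_0(z')+o(\delta_k).\]
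So $u-u_0$ is bounded by \eqref{eq:pos}, and hence $u-U(\cdot,t_*)$ is bounded. By Proposition \ref{prop:lin} (ii), this difference annihilates $\mathcal S_0$. It is therefore constant, and \eqref{eq:turn} gives $\partial_yu(0)>0$.

However, each $D^k_{t_*}$ is a subgraph in the direction $e_{d+1}$, so a point stays in $D^k_{t_*}$ when its $y$ coordinate is lowered. By \eqref{eq:profile}, $u$ is nonincreasing in $y$. This contradiction proves the claim of Step 3.

\emph{Step 5. Conclusion.} Fix $k$ and $\g_0$ as in the claim, and take a gravity parameter in $(0,\g_0]$. Suppose that $\nabla f$ stayed bounded on $[0,T_*)$. By Lemma \ref{lem:graph} (ii), it would then be bounded in $C^{3/4}$ on $[T_*/2,T_*)$. Proposition \ref{prop:cont} would bound all Sobolev norms, which contradicts $T_*<\infty$. Hence the slope is unbounded as $t\uparrow T_*$.

Finally, given $\g>0$, put $r_0=\min\{1,(\g_0/\g)^{1/2}\}$ and $f_0=r_0\varphi_k(\cdot/r_0)$. By \eqref{eq:scaling}, the problem with data $rf_0(\cdot/r)$ and parameter $\g$ is a rescaling of the problem with data $\varphi_k$ and parameter $(rr_0)^2\g\le\g_0$. Its slope therefore blows up at a time $T_*\le(rr_0)^3t_*\le r^3$. \qed

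\appendix

\section{Proof of Proposition \ref{prop:cont}}\label{app}

In this appendix, constants depend on $d$, $m$, $M$, and $\g$. We use the standard Moser estimates \cite{BCD11,T11}. If $l=l_1+\dots+l_p$, then
\begin{equation}\label{eq:moser}
\Big\Vert\prod_{i=1}^p\nabla^{l_i}u_i\Big\Vert_{L_2}\lesssim\sum_{i=1}^p\norm{\nabla^lu_i}{L_2}\prod_{j\ne i}\norm{u_j}{L_\infty}.
\end{equation}
Also, if $\mathcal B$ is smooth with $\mathcal B(0)=0$, then $\Vert\mathcal B(u)\Vert\le\mathcal F(\norm{u}{L_\infty})\Vert u\Vert$ in $\dot H^\sigma$ and in $C^\sigma$ for $\sigma>0$.

Put
\[B(\xi)=\frac{\xi}{\sqrt{1+|\xi|^2}},\qquad a=B'(\nabla f),\qquad g=-\Div B(\nabla f)+\g f.\]
The matrix $a$ is symmetric, uniformly positive, and bounded in $C^{3/4}$.

\emph{Step 1. Low-order bounds.} Since $\nabla f$ is bounded, $\mathcal E(f)$ is comparable to $\norm{f}{H^1}^2$. By the trace theorem, $\norm{g}{\dot H^{1/2}}\lesssim\norm{\nabla\phi_g}{L_2}$. We have $g=(\mathcal L+\g)f$, where $\mathcal L=-\Div((1+|\nabla f|^2)^{-1/2}\nabla)$. As a quadratic form, $\mathcal L$ is comparable to $-\Delta$. The square root is operator monotone, so $\norm{\mathcal L^{1/4}\cdot}{L_2}$ is comparable to the $\dot H^{1/2}$ norm. The spectral theorem now gives $\norm{f}{\dot H^{1/2}}\lesssim\norm{g}{\dot H^{1/2}}$. Thus \eqref{eq:low} follows from \eqref{eq:energy}. In particular, $f$ is bounded.

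\emph{Step 2. Interpolation.} Fix a time at which $f\ne0$, and set
\[L=\norm{f}{\dot H^{1/2}},\qquad N=\max\{L,\norm{f}{\dot H^{m+5/2}}\},\qquad\Lambda=(N/L)^{1/(m+2)}\ge1.\]
Then
\begin{equation}\label{eq:interp}
\norm{f}{\dot H^{m+5/2-\sigma}}\le N\Lambda^{-\sigma}\qquad\text{for }0\le\sigma\le m+2.
\end{equation}
Since $L\lesssim1$, Bernstein's inequality gives, for $j\ge0$,
\[\norm{P_jf}{L_\infty}\lesssim\min\big\{2^{-7j/4},\,2^{-j(m+5/2-d/2)}\Lambda^{m+2}\big\}.\]
The two bounds agree at $2^j=\Lambda^{q}$, where $q=(m+2)/(m+3/4-d/2)$. Choose $m_0(d)\ge d+4$ so that $q\le40/39$ for $m\ge m_0$. Summing in $j$, we obtain
\[\norm{\nabla^2f}{L_\infty}\lesssim\Lambda^{1/3},\qquad\norm{g}{C^{1+1/20}}\lesssim\norm{f}{C^{3+1/20}}\lesssim\Lambda^{4/3}.\]
Let $v(x,z)=\phi_g(x,z+f(x))$ for $z\le0$. By Proposition \ref{prop:harm} (iii),
\begin{equation}\label{eq:sup}
\norm{\nabla_{x,z}v(\cdot,z)}{L_\infty}\lesssim\frac{\Lambda^{4/3}}{1+|z|},\qquad\norm{\partial_tf}{L_\infty}\lesssim\Lambda^{4/3}.
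\end{equation}

For a multi-index $\gamma$, let $\mathcal C_\gamma=\partial^\gamma B(\nabla f)-a\nabla\partial^\gamma f$. A derivative of order $j$ of $\mathcal C_\gamma$ is a sum of terms of the following form: a bounded function times $p\ge2$ derivatives of $\nabla^2f$, of total order $|\gamma|+j-p$. If $|\gamma|+j\le m+2$, then by \eqref{eq:moser} and \eqref{eq:interp} such a term has $L_2$ norm at most
\[C\Lambda^{(p-1)/3}\norm{f}{\dot H^{|\gamma|+j-p+2}}\lesssim N\Lambda^{|\gamma|+j-m-13/6}.\]
Interpolating between consecutive integers $j$, we get
\begin{equation}\label{eq:comm}
\norm{\mathcal C_\gamma}{\dot H^{m+3/2-|\gamma|}}\lesssim N\Lambda^{-2/3}\qquad\text{for }|\gamma|\in\{m,m+1\}.
\end{equation}

\emph{Step 3. The Dirichlet-Neumann operator.} The function $v$ solves $\Div_{x,z}(A\nabla_{x,z}v)=0$, where
\[A=\begin{bmatrix}I&-\nabla f\\-(\nabla f)^T&1+|\nabla f|^2\end{bmatrix},\]
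and its conormal derivative at $z=0$ is $-\partial_tf$. For a horizontal multi-index with $|\gamma|=m$, put $\mathcal R_\gamma=[\partial^\gamma,A]\nabla_{x,z}v$. For every $\chi\in\dot H^1(\{z<0\})$,
\begin{equation}\label{eq:weak}
-\int\partial^\gamma\partial_tf\,\chi(\cdot,0)\,dx=\iint(A\nabla_{x,z}\partial^\gamma v+\mathcal R_\gamma)\cdot\nabla_{x,z}\chi\,dx\,dz.
\end{equation}
The norms $V_j=\norm{\nabla_x^j\nabla_{x,z}v}{L_2}$ are finite, as one sees with difference quotients. We apply \eqref{eq:moser} for each $z$ and use \eqref{eq:interp} and \eqref{eq:sup}:
\[\norm{\mathcal R_\gamma}{L_2}\lesssim\Lambda^{1/3}V_{m-1}+\Lambda^{4/3}\norm{f}{\dot H^{m+1}}\lesssim\Lambda^{1/3}V_{m-1}+N\Lambda^{-1/6}.\]
Moreover, $V_0\lesssim\norm{g}{\dot H^{1/2}}\lesssim N\Lambda^{-m}$, so
\[V_{m-1}\lesssim V_0^{1/m}V_m^{1-1/m}\lesssim\Lambda^{-1}N^{1/m}V_m^{1-1/m}.\]
The choice $\chi=\partial^\gamma v-e^{z|\nabla|}\partial^\gamma g$ in \eqref{eq:weak} gives
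\[V_m\lesssim\norm{g}{\dot H^{m+1/2}}+\sum_\gamma\norm{\mathcal R_\gamma}{L_2}\lesssim N+N^{1/m}V_m^{1-1/m}.\]
Hence $V_m\lesssim N$ and $\norm{\mathcal R_\gamma}{L_2}\lesssim N\Lambda^{-1/6}$. We use \eqref{eq:weak} again, first with a general $\chi$ and then with $\chi=\partial^\gamma v$. This gives
\begin{equation}\label{eq:dt}
\norm{\partial^\gamma\partial_tf}{\dot H^{-1/2}}\lesssim N,\qquad\sum_{|\gamma|=m}\int\partial^\gamma g\,\partial^\gamma\partial_tf\,dx\le-c\norm{g}{\dot H^{m+1/2}}^2+CN^2\Lambda^{-1/6}.
\end{equation}

\emph{Step 4. Coercivity.} Let $|\gamma|=m+1$ and $U=\nabla\partial^\gamma f$. Then
\[\int\partial^\gamma g\,|\nabla|\partial^\gamma f\,dx\ge\int(aU+\mathcal C_\gamma)\cdot|\nabla|U\,dx.\]
The commutator $[|\nabla|^{1/2},a]$ is bounded on $L_2$, because its kernel is dominated by the integrable function $C\min\{1,|x-x'|^{3/4}\}|x-x'|^{-d-1/2}$. By \eqref{eq:interp} and \eqref{eq:comm}, the right side is therefore at least $c\norm{U}{\dot H^{1/2}}^2-CN^2\Lambda^{-1/2}$. The left side is at most $\norm{g}{\dot H^{m+1/2}}\norm{f}{\dot H^{m+5/2}}$. Summing over $\gamma$, we obtain
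\begin{equation}\label{eq:coerc}
\norm{f}{\dot H^{m+5/2}}^2\lesssim\norm{g}{\dot H^{m+1/2}}^2+N^2\Lambda^{-1/2}.
\end{equation}

\emph{Step 5. The energy.} Write $f_\gamma=\partial^\gamma f$ and define
\[E=\frac12\sum_{|\gamma|=m}\int\big(a\nabla f_\gamma\cdot\nabla f_\gamma+\g f_\gamma^2\big)\,dx.\]
Since $\partial^\gamma g=-\Div(a\nabla f_\gamma+\mathcal C_\gamma)+\g f_\gamma$, we have
\[E'=\sum_{|\gamma|=m}\int\Big(\partial^\gamma g\,\partial_tf_\gamma+\Div\mathcal C_\gamma\,\partial_tf_\gamma+\frac12\partial_ta\nabla f_\gamma\cdot\nabla f_\gamma\Big)dx.\]
The second term is $O(N^2\Lambda^{-2/3})$ by \eqref{eq:comm} and \eqref{eq:dt}. In the third term, $\partial_ta=B''(\nabla f)\nabla\partial_tf$. We integrate by parts to move this gradient off $\partial_tf$. By \eqref{eq:interp} and \eqref{eq:sup}, the result is bounded by
\[C\norm{\partial_tf}{L_\infty}\Big(\norm{f}{\dot H^{m+1}}\norm{f}{\dot H^{m+2}}+\norm{\nabla^2f}{L_\infty}\norm{f}{\dot H^{m+1}}^2\Big)\lesssim N^2\Lambda^{-2/3}.\]
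Together with \eqref{eq:dt} and \eqref{eq:coerc}, this yields
\[E'+c\norm{f}{\dot H^{m+5/2}}^2\le CN^2\Lambda^{-1/6}.\]
If $\Lambda$ exceeds a large constant $\Lambda_0$, then $N=\norm{f}{\dot H^{m+5/2}}$ and the right side is absorbed by the left. Otherwise $N\le\Lambda_0^{m+2}L$. In both cases \eqref{eq:high} follows. \qed

\end{document}
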